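\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ind}{Ind}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\kg}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\kp}{\mathfrak{p}}
\newcommand{\kt}{\mathfrak{t}}
\newcommand{\kh}{\mathfrak{h}}
\newcommand{\ka}{\mathfrak{a}}
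\newcommand{\kl}{\mathfrak{l}}
\newcommand{\kq}{\mathfrak{q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\hn}{\widehat{\nabla}}
\newcommand{\hJ}{\widehat{J}}
\newcommand{\hL}{\widehat{L}}

\begin{document}

\title{Geometric quantization and the Plancherel decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let a real reductive group $G$ act properly on a $\Spin^c$-manifold $M$, for example a $\Spin^c$-prequantized Hamiltonian manifold. Both $G$ and $M/G$ may be noncompact. We assume that the invariant polynomials of the momentum map define a proper map on $M/G$, and that generic infinitesimal stabilizers are abelian. We show that the $L^2$-kernel of a deformed Dirac operator has finite multiplicities in its Plancherel decomposition, and that the virtual multiplicity of almost every tempered representation is the index of a Dirac operator on the reduced space at its coadjoint orbit. So quantization commutes with reduction on the continuous spectrum as well as on the discrete spectrum, without passing to high powers of a line bundle.
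\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

Geometric quantization attaches a representation $Q(M)$ of a Lie group $G$ to a Hamiltonian $G$-manifold $M$, with momentum map $\mu\colon M\to\kg^*$. The orbit method attaches a coadjoint orbit $G\cdot\xi_\pi$ to an irreducible representation $\pi$. The principle that \emph{quantization commutes with reduction} relates the two. It predicts that the multiplicity of $\pi$ in $Q(M)$ is the quantization of the reduced space $M_{\xi_\pi}=\mu^{-1}(G\cdot\xi_\pi)/G$.

For compact $G$ and $M$, one defines $Q(M)$ as the equivariant index of a Dirac operator. The principle goes back to Guillemin and Sternberg \cite{GS}. It was proved by Meinrenken and Sjamaar \cite{Me,MS}, and analytically by Tian and Zhang \cite{TZ}. The version that matches Harish-Chandra's parametrization of representations is the $\Spin^c$-version of Paradan and Vergne \cite{Pa1,PV}. If generic infinitesimal stabilizers are abelian, it reads
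\begin{equation}\label{eq compact}
Q(M)=\bigoplus_{\pi\in\widehat G}Q(M_{\xi_\pi})\,\pi .
\end{equation}
For compact $G$, compactness of $M$ can be replaced by properness of $\mu$. This is Ma and Zhang's solution of Vergne's conjecture \cite{MaZ} (see also \cite{Pa2}), whose $\Spin^c$-version is due to Hochs and Song \cite{HS1}. In that setting $Q(M)$ can be defined through the $L^2$-kernel of a deformed Dirac operator \cite{Br1}.

\subsection{Noncompact groups and orbit spaces}

If a noncompact reductive group acts properly on $M$, then the $L^2$-sections of a vector bundle over $M$ form a tempered representation. The sum \eqref{eq compact} should then become a direct integral with respect to Plancherel measure,
\begin{equation}\label{eq goal}
Q(M)=\int^{\oplus}_{\widehat G}Q(M_{\xi_\pi})\,\pi\,d\pi .
\end{equation}
Continuous spectrum already occurs for a free particle, since the quantization of $T^*\R^n$ should be $L^2(\R^n)$.

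For compact $M/G$, there are results at the trivial representation \cite{HL,MZ}, at the discrete series \cite{Ho}, and in the $K$-theory of group $C^*$-algebras \cite{HM2}. Hochs and Mathai \cite{HM1} allowed both $G$ and $M/G$ to be noncompact. They deformed the Dirac operator by means of a family of inner products on $\kg^*$, and proved that its index on $G$-invariant sections equals $Q(M_0)$ for high powers of the prequantum line bundle. Their index was developed further by Braverman \cite{Br2}. It is a single integer, belonging to the trivial representation.

Hochs and Song \cite{HS2} point out two obstacles to treating other representations in this way: $\widehat G$ is not discrete, and its elements are infinite-dimensional. They construct an index in a $K$-homology group instead. In \cite{HS3} they treat discrete series multiplicities, for metrics of a product form. Paradan \cite{Pa3} treats proper actions with proper momentum maps. There $\mu$ takes strongly elliptic values, and only the discrete series occurs. Other series of representations have been related to reduced spaces for particular manifolds \cite{CHW}, and in formulas for $K$-types \cite{DV,HSY2}. We know of no earlier general result of the form \eqref{eq goal}.

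\subsection{Summary of results and strategy of proof}

This paper proves \eqref{eq goal} for connected linear reductive groups. Let $D$ be a $G$-equivariant $\Spin^c$-Dirac operator on $M$. An invariant one-form $\theta$ has a momentum map $\nu_\theta\colon M\to\kg^*$. We call $\theta$ \emph{taming} if $\nu_\theta$ avoids the nilpotent cone outside a cocompact set. For compact $G$ this cone is $\{0\}$, and one recovers the usual condition. Let $D_{f\theta}$ be the deformation of $D$ by Clifford multiplication by $f\theta$, for a positive invariant function $f$.

\begin{theorem}\label{thm intro 1}
If $\theta$ is taming and $f$ grows suitably fast, then
\[
\ker_{L^2}(D^{\pm}_{f\theta})\cong\int^{\oplus}_{\widehat G}m^{\pm}_\pi\,\pi\,d\pi ,
\]
with finite multiplicities $m^{\pm}_\pi$. The difference $m_\pi=m^+_\pi-m^-_\pi$ is a Fredholm index, defined for every $\pi\in\widehat G$.
\end{theorem}

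We define $Q(M)=\int^{\oplus}m_\pi\,\pi\,d\pi$, using a form $\theta$ that is \emph{adapted} to $\mu$ (Definition \ref{def adapted}). The deformation of Hochs and Mathai is of this type, for a suitable family of inner products and a suitable Riemannian metric. Say that $\mu$ is \emph{proper modulo $G$} if the invariant polynomials of $\mu$ define a proper map on $M/G$. This allows $\mu$ to take hyperbolic and nilpotent values. Let $\Crit(\mu)$ be the set of points $x$ at which the semisimple part of $\mu(x)$ lies in the stabilizer algebra $\kg_x$.

\begin{theorem}\label{thm intro 2}
Suppose that $\mu$ is proper modulo $G$, that $\Crit(\mu)$ is cocompact, and that generic infinitesimal stabilizers are abelian. Then adapted forms exist, and \eqref{eq goal} holds for each of them.
\end{theorem}

Singular reduced spaces are allowed. The assumption on $\Crit(\mu)$ can be dropped if $Q(M)$ is defined by an exhaustion of $M$, as in \cite{MaZ} (Corollary \ref{cor exhaustion}). Some properness assumption is needed: for $G=\SL(2,\R)$ and $M=T^*G$, the reduced spaces $M_{\xi_\pi}$ are noncompact, and $L^2(G)$ has infinite multiplicities. Theorem \ref{thm intro 2} also leads to an exact formula for the invariant index of Hochs and Mathai (Corollary \ref{cor invariant}).

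Theorem \ref{thm intro 1} holds because, at high frequencies, an irreducible representation is concentrated on the nilpotent cone. The main difficulty in Theorem \ref{thm intro 2} is to replace the infinite-dimensional representation $\pi$ by its orbit $\cO$. We first deform $\nu_\theta$ until its values at infinity are almost normal matrices. The deformed Dirac operator then almost commutes with the projection onto the $K$-types in a large polytope of a particular shape, where $K<G$ is maximal compact. It follows that $m_\pi$ depends only on $\pi|_K$. The same truncation applies to a Dirac operator on $M\times\cO$. Since $\pi|_K$ is the $K$-equivariant quantization of $\cO$, by a theorem of Paradan \cite{Pa1} and Hochs, Song and Yu \cite{HSY1}, we find that $m_\pi$ is an invariant index on $M\times\cO$. That index localizes to the reduced space.

Several ingredients come from earlier work. The role of the nilpotent cone is familiar from wave front sets \cite{Howe}, and the limit measures in Appendix \ref{app estimate} are close to those of Nelson and Venkatesh \cite{NV}. Polytopes of the shape we need occur in nonabelian symplectic cutting \cite{Wo,Me}. The final localization combines the method of \cite{TZ} with an inequality of Paradan and Vergne \cite{PV}.

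\subsection{Outline of this paper}

The deforming one-forms are constructed in Section \ref{sec forms}. Section \ref{sec results} contains the precise results and some special cases. Theorem \ref{thm intro 1} is proved in Section \ref{sec index}. Section \ref{sec truncate} contains the truncation argument, and Section \ref{sec localize} completes the proof of Theorem \ref{thm intro 2}. An estimate for unitary representations is proved in Appendix \ref{app estimate}.

\subsection{Notation and conventions}

Throughout, $G$ is a closed, connected subgroup of $\mathrm{GL}(n,\R)$ that is stable under transposition, $K=G\cap \mathrm{O}(n)$, and $\kg=\kk\oplus\kp$ is the Cartan decomposition. We use the inner product $\tr(XY^T)$ on $\kg$, and orthonormal bases $\{k_i\}$ of $\kk$ and $\{p_j\}$ of $\kp$. We identify $\kg^*$ with $\kg$ by $\langle\xi,X\rangle=-\tr(\xi X)$, and write $\xi=\xi_\kk+\xi_\kp$. If $\xi$ has eigenvalues $a_1,\dots,a_n$, set
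\[
\ell(\xi)=\bigl(|a_1|^2+\dots+|a_n|^2\bigr)^{1/2}.
\]
This function is continuous, homogeneous and $G$-invariant. Its zero set is the nilpotent cone $\cN$, on which $|\xi_\kk|=|\xi_\kp|$. We call $\xi$ \emph{normal} if $[\xi_\kk,\xi_\kp]=0$. Then $\ell(\xi)=|\xi|$, so $0$ is the only normal element of $\cN$.

For $X\in\kg$, we put $X^M_x=\frac{d}{dt}\big|_{t=0}\exp(-tX)x$, and $L_X$ denotes the action of $X$ on sections. An invariant set is \emph{cocompact} if its quotient by $G$ is compact. Clifford multiplication $\gamma$ is self-adjoint, with $\gamma(v)^2=|v|^2$, and Dirac operators are given by $D=-i\sum_j\gamma(e_j)\nabla_{e_j}$. The index of an odd self-adjoint operator is the graded dimension of its kernel. Finally, $\widehat G_B$ is the set of $\pi\in\widehat G$ whose infinitesimal character has norm at most $B$.

\section{Invariant one-forms and the nilpotent cone}\label{sec forms}

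\subsection{Momentum maps of one-forms}

Let $G$ act properly on a manifold $M$. By Abels' theorem \cite{Ab}, $M=G\times_KN$ for a $K$-invariant submanifold $N$. At $x\in N$ we have $\kg_x\subset\kk$ and $T_xM=T_xN\oplus\kp$, where $X\in\kp$ is identified with $X^M_x$. Translating the fixed inner product from $N$ gives an invariant family of inner products $(\cdot,\cdot)_x$ on $\kg^*$, in the sense of \cite{HM1}. We use this family unless stated otherwise.

The \emph{momentum map} of an invariant one-form $\theta$ is defined by $\langle\nu_\theta,X\rangle=\theta(X^M)$. It is equivariant, and $\nu_\theta(x)$ lies in the annihilator $\kg_x^\perp$. Giving $\theta$ amounts to giving the pair $(\theta_N,\varphi)$, where $\theta_N$ is its restriction to $N$ and $\varphi=(\nu_\theta)_\kp|_N$.

An equivariant map $\Phi\colon M\to\kg^*$ has a dual map $\Phi^*\colon M\to\kg$ with respect to a family of inner products. Let $V_\Phi(x)=\Phi^*(x)^M_x$, and let $\theta_\Phi$ be the one-form dual to $V_\Phi$ for an invariant Riemannian metric. Then $\langle\nu_{\theta_\Phi},\Phi^*\rangle=|V_\Phi|^2$, so $\nu_{\theta_\Phi}$ and $V_\Phi$ have the same zeroes. Also $(\nu_\theta,\Phi)=\theta(V_\Phi)$ for every $\theta$. Hence
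\begin{equation}\label{eq segment}
(\nu_\theta(x),\Phi(x))_x>0\ \Longrightarrow\ \nu_{(1-t)\theta+t\theta_\Phi}(x)\neq0\quad\text{for all }t\in[0,1].
\end{equation}

\begin{lemma}\label{lem select}
Let $\mathcal C\subset M\times\kg^*$ be open and invariant. Suppose that every fibre $\mathcal C_x$ is convex and contains a $G_x$-fixed element of $\kg_x^\perp$. Then there is an invariant one-form $\theta$ with $\nu_\theta(x)\in\mathcal C_x$ for all $x$.
\end{lemma}
\begin{proof}
Such an element is a $G_x$-invariant covector on $T_x(G\cdot x)$. By the slice theorem it extends to an invariant one-form near $G\cdot x$, which has the required property on a smaller invariant neighbourhood. Patch these forms with an invariant partition of unity.
\end{proof}

\subsection{Critical points}

An equivariant map $\mu\colon M\to\kg^*$ is an \emph{abstract momentum map} if, for each $X\in\kg$, the function $\langle\mu,X\rangle$ is locally constant on the zero set of $X^M$. Let $\mu^\circ(x)$ be the orthogonal projection of $\mu(x)$ onto $\kg_x$.

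\begin{lemma}\label{lem finite}
If $x$ lies in a small slice at $x_0$, then $\mu^\circ(x)$ is the projection of $\mu^\circ(x_0)$ onto $\kg_x$. The function $|\mu^\circ|$ is upper semicontinuous, and takes finitely many values on each cocompact set.
\end{lemma}
\begin{proof}
Every $X\in\kg_x\subset\kg_{x_0}$ fixes the segment from $x_0$ to $x$, so $\langle\mu(x),X\rangle=\langle\mu(x_0),X\rangle$. The other claims follow, because $\mu^\circ(x_0)$ is fixed by $G_{x_0}$, and a slice has finitely many orbit types.
\end{proof}

Consider the continuous function $P(\eta,\xi)=\frac12\bigl(\ell(\eta+\xi)^2-\ell(\eta)^2-\ell(\xi)^2\bigr)$. Let $\xi^\dagger$ be the matrix that acts as $\bar a$ on the generalized $a$-eigenspace of $\xi$. If $\eta$ commutes with $\xi$, then simultaneous triangularization gives
\begin{equation}\label{eq commuting}
P(\eta,\xi)=\operatorname{Re}\tr(\eta\xi^\dagger),\qquad
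\ell(\xi+t\eta)^2=\ell(\xi)^2+2tP(\eta,\xi)+t^2\ell(\eta)^2 .
\end{equation}
So $P(\cdot,\xi)$ is linear on the centralizer of $\xi$, and vanishes on its nilpotent elements. Now $\mu^\circ(x)$ commutes with $\mu(x)$, and $\mu^\circ(x)^\dagger=-\mu^\circ(x)$. Hence $P(\mu,\mu^\circ)=|\mu^\circ|^2$, and
\begin{equation}\label{eq pythagoras}
\ell(\mu-\mu^\circ)^2=P(\mu-\mu^\circ,\mu)=\ell(\mu)^2-|\mu^\circ|^2 .
\end{equation}
Let $\Crit(\mu)$ be the closed set on which \eqref{eq pythagoras} vanishes. The nilpotent part of $\mu(x)$ commutes with $\kg_x$, and so annihilates it. Therefore $x\in\Crit(\mu)$ if and only if the semisimple part of $\mu(x)$ lies in $\kg_x$.

\subsection{Adapted forms}

\begin{definition}\label{def adapted}
An invariant one-form $\theta$ is \emph{taming} if $\nu_\theta^{-1}(\cN)$ is cocompact. A taming form is \emph{adapted} to $\mu$ if there is a function $\varepsilon\in C_0(M/G)$ such that, outside a cocompact set,
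\[
\ell(\mu+t\nu_\theta)\geq\ell(\mu)-\varepsilon\quad\text{for all }t\geq0 .
\]
\end{definition}

\begin{proposition}\label{prop adapted}
If $\Crit(\mu)$ is cocompact, then adapted forms exist. In fact $\theta_\mu$ is adapted, for some invariant family of inner products on $\kg^*$ and some complete invariant metric on $M$.
\end{proposition}
\begin{proof}
Work on $M\setminus\Crit(\mu)$. By Lemma \ref{lem finite}, there are positive, continuous, invariant functions $a<\ell(\mu)^2-|\mu^\circ|^2$ and $\varepsilon<\ell(\mu)$, with $\varepsilon$ tending to zero at infinity in $M/G$. Let $\mathcal G$ be the set of pairs $(x,\eta)$ with
\[
\ell(\eta)>0,\qquad \ell(\mu(x)+t\eta)>\ell(\mu(x))-\varepsilon(x)\ \text{ for all }t\geq 0 .
\]
This set is open, because the first condition implies the second for large $t$, locally uniformly. For $\delta>0$, let $C_x(\delta)$ be the convex hull of
\[
\bigl\{\eta;\ |\eta|_x<|\mu(x)|_x+1,\ |[\eta,\mu(x)]|_x<\delta,\ P(\eta,\mu(x))>a(x)\bigr\}.
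\]
It contains $\mu(x)-\mu^\circ(x)$, by \eqref{eq pythagoras}.

Suppose that $x_j\to x$, $\delta_j\to0$, and that $\eta_j\in C_{x_j}(\delta_j)$ converges to $\eta$. By Carath\'eodory's theorem and \eqref{eq commuting}, $\eta$ commutes with $\mu(x)$ and $P(\eta,\mu(x))\geq a(x)$. So $(x,\eta)\in\mathcal G$. Hence there is a positive, continuous, invariant function $\delta$ with $C_x(\delta(x))\subset\mathcal G_x$ for all $x$. Apply Lemma \ref{lem select} to these convex sets, and cut off the resulting form near $\Crit(\mu)$. This gives an adapted form $\theta$.

Outside a cocompact set, the $G_x$-fixed vectors $\mu(x)$ and $\nu_\theta(x)$ are nonzero and not negatively proportional. So they have positive product for some $G_x$-invariant inner product. A partition of unity gives an invariant family of inner products with $\theta(V_\mu)>0$ outside a cocompact set. There, choose an invariant metric with $V_\mu\perp\ker\theta$ and $|V_\mu|^2=\theta(V_\mu)$, so that $\theta_\mu=\theta$. Adding $d\rho\otimes d\rho$, for an invariant function $\rho$ that is proper on $M/G$, makes the metric complete and does not change $\theta_\mu$.
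\end{proof}

\subsection{Normal elements}

For $b\geq1$, let $\cS_b$ be the compact set of normal $\xi$ with $b^{-2}|\xi_\kk|^2+|\xi_\kp|^2=1$. It is disjoint from $\cN$.

\begin{lemma}\label{lem normal}
Let $\delta>0$, and suppose that $\nu_\theta$ avoids $\cN$ on a cocompact set $A$. Then $\theta$ is homotopic, through invariant forms with this property, to a form whose momentum map is within distance $\delta$ of $\cS_b$ on $A\cap N$.
\end{lemma}
\begin{proof}
It suffices to deform $\nu_\theta$, on a compact neighbourhood of $A\cap N$ in $N$, through continuous $K$-equivariant maps $\nu$ with $\nu(x)\in\kg_x^\perp\setminus\cN$. Indeed, such maps are uniformly approximated by momentum maps of one-forms, by Lemma \ref{lem select}, and nearby approximations can be joined linearly.

First rescale $\nu$ so that $\ell(\nu)=1$. Then apply the flow $\dot\xi=-[m(\xi),\xi]$, where $m(\xi)=[\xi,\xi^T]$ (compare \cite{Ne}). This flow is $K$-equivariant and tangent to orbits. If $X\in\kk$ commutes with $\xi$, then it commutes with $m(\xi)$, so $\langle\xi,X\rangle$ is conserved. The flow is a multiple of the negative gradient flow of $|m|^2$, and $\frac{d}{dt}|\xi|^2=-2|m|^2$. Hence $|m|^2\leq|\xi(0)|^2/2t$ at time $t$. After a long time, $\nu$ is therefore uniformly close to $\cS_1$. Finally, multiply $\nu_\kk$ by a factor that increases from $1$ to $b$.
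\end{proof}

\section{Assumptions and results}\label{sec results}

\subsection{Assumptions}\label{sec assumptions}

Let $M$ be a complete, even-dimensional Riemannian manifold, with a proper isometric action by $G$ and an equivariant $\Spin^c$-structure. Let $S=S^+\oplus S^-$ be the spinor bundle. An invariant Hermitian connection on the determinant line bundle defines a Dirac operator $D$ on $S$. It also defines an abstract momentum map $\mu$, by
\[
2i\langle\mu,X\rangle=L_X-\nabla_{X^M}.
\]
For a $\Spin^c$-prequantized Hamiltonian manifold \cite{Pa1}, $\mu$ is the symplectic momentum map. For an invariant one-form $\theta$, we set
\[
D_\theta=D-\gamma(\theta).
\]
This is the Dirac operator of the connection $\nabla^\theta=\nabla-i\theta$ on $S$. For $\theta=\theta_\mu$, it is the deformation used in \cite{HM1,HM2}.

The multiplicity formula requires the following conditions.
\begin{itemize}
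\item[(A1)] For some $c\in(0,\infty]$, the function $\ell\circ\mu$ is a proper map $M/G\to[0,c)$.
\item[(A2)] The set $\Crit(\mu)$ is cocompact.
\item[(A3)] The points $x$ for which $\kg_x$ is abelian are dense.
\end{itemize}
For $c=\infty$, (A1) says that $\mu$ is proper modulo $G$. If $M$ is connected, (A3) holds as soon as one algebra $\kg_x$ is abelian.

\subsection{Tempered representations and reduced spaces}\label{sec tempered}

Let $\kh=\kt_H\oplus\ka$ be a Cartan subalgebra with $\kt_H\subset\kk$ and $\ka\subset\kp$. Let $H$ be its centralizer, and $P=M_PAN_P$ an associated parabolic subgroup. Let $\sigma$ be a discrete series representation of $M_P$, with Harish-Chandra parameter $i\lambda\in i\kt_H^*$. Let $\zeta\in\ka^*$ be orthogonal to no root of $(\kg,\ka)$. We call
\[
\pi=\Ind_P^G(\sigma\otimes e^{i\zeta}\otimes1)
\]
a \emph{regular} tempered representation. By results of Harish-Chandra, these representations are irreducible, and their complement in $\widehat G$ has Plancherel measure zero (see \cite{Kn}). Put $\xi=\xi_\pi=\lambda+\zeta$. The orbit $\cO=G\cdot\xi\cong G/H$ is closed. The map $y\mapsto y_\kk$ is proper on $\cO$, because $|y_\kk|^2-|y_\kp|^2$ is constant there.

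\begin{theorem}[Paradan; Hochs--Song--Yu]\label{thm HSY}
There is a $K$-equivariant graded spinor bundle $S_\pi\to\cO$, with a connection whose momentum map is $\Phi_\cO(y)=y_\kk$, such that Braverman's $K$-equivariant index of $S_\pi$ for the taming map $\Phi_\cO$ equals $\pi|_K$.
\end{theorem}

This is \cite[Theorem 3.11]{HSY1} together with \cite[Proposition 2.4]{HSY2}; the discrete series case is in \cite{Pa1}.\footnote{We absorb the sign in these references into the grading. The shift denoted there by $\rho^{G,M}$ is half the trace of $\kt_H$ on the Lie algebra of $N_P$, which is zero. The references assume that $G$ has compact centre. In general $G$ is the product of such a group and a vector group, which affects neither $G/H$ nor $\pi|_K$.} Braverman's index is the graded $L^2$-kernel of the Dirac operator deformed by $f\theta_{\Phi_\cO}$, for a function $f$ of suitable growth.

Suppose that $\xi$ is a regular value of $\mu$, and that (A1) holds with $\ell(\xi)<c$. Then
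\[
M_\xi=\{(x,y)\in N\times\cO;\ \mu(x)=y\}/K
\]
is a compact orbifold. Along the set $\{\mu(x)=y\}$ we have $TM\oplus T\cO\cong TM_\xi\oplus\kg\oplus\kg^*$, where $\kg$ gives the orbit directions and $\kg^*$ the normal directions. We define a spinor bundle $S_\xi\to M_\xi$ by
\begin{equation}\label{eq reduced}
S\boxtimes\overline{S_\pi}\cong S_\xi\otimes\textstyle\bigwedge\kg_\C .
\end{equation}
Here $\bigwedge\kg_\C$ is the spinor module of $\kg\oplus\kg^*$. It is graded so that the Gaussian spanning the $L^2$-kernel of
\begin{equation}\label{eq Bott}
\sum_j\Bigl(-i\gamma(e^j)\frac{\partial}{\partial\eta_j}-\eta_j\gamma(e_j)\Bigr)
\end{equation}
on $\kg^*$ is even, where $\{e_j\}$ and $\{e^j\}$ are dual orthonormal bases of $\kg$ and $\kg^*$. Then $Q(M_\xi)$ is the index of the orbifold Dirac operator on $S_\xi$.

For singular values $\xi$, we define $Q(M_\xi)$ as a localized index (Definition \ref{def reduced}). It depends only on a neighbourhood of $\mu^{-1}(\cO)$, and is zero if $M_\xi$ is empty. If generic stabilizers are finite, it is given by shift desingularization, as in \cite{MS,PV}. That is, it is the index on $M_{\xi'}$ for any regular value $\xi'\in\kh^*$ close to $\xi$, where $S_\pi$ is transported to $G\cdot\xi'\cong G/H$ (Proposition \ref{prop orbifold}).

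\subsection{Quantization; the main results}

Let $\pi\in\widehat G$ act on $V_\pi$. Let $\HH_\pi$ be the Hilbert space of $G$-invariant sections of $S\otimes V_\pi^*$ that are square-integrable over $M/G$, for the quotient measure. The operator $D_\theta$ induces an operator $D_{\theta,\pi}$ on $\HH_\pi$. For trivial $\pi$, this is the setting of \cite{HM1}. The growth condition that makes a function \emph{admissible} is given in Subsection \ref{sec Fredholm}.

\begin{theorem}\label{thm finite}
Let $\theta$ be taming. Then admissible functions $f$ exist. For each of them and for all $\pi\in\widehat G$, the operator $D_{f\theta,\pi}$ is Fredholm. Its index $m_\pi$ does not depend on $f$, the metric or the connection. Moreover,
\[
\ker_{L^2}(D^\pm_{f\theta})\cong\int^\oplus_{\widehat G}\ker(D^\pm_{f\theta,\pi})\otimes V_\pi\,d\pi .
\]
\end{theorem}

\begin{theorem}\label{thm K types}
Let $\theta$ be taming and $B>0$. There is a finite-dimensional virtual representation $I$ of $K$ such that $m_\pi=\dim(I\otimes V_\pi^*)^K$ for all $\pi\in\widehat G_B$.
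\end{theorem}

\begin{definition}
If $\theta$ is adapted to $\mu$ and $f$ is admissible, the \emph{quantization} of $M$ is the virtual representation
\[
Q(M)=\ker_{L^2}(D^+_{f\theta})\ominus\ker_{L^2}(D^-_{f\theta})=\int^\oplus_{\widehat G}m_\pi\,\pi\,d\pi .
\]
\end{definition}

\begin{theorem}[Quantization commutes with reduction]\label{thm main}
Assume (A1)--(A3), and let $\theta$ be adapted to $\mu$. For every regular tempered representation $\pi$ with $\ell(\xi_\pi)<c$,
\[
m_\pi=Q(M_{\xi_\pi}).
\]
\end{theorem}

For $c=\infty$ this gives Theorem \ref{thm intro 2}, and shows that $Q(M)$ is independent of $\theta$.

\subsection{Special cases}

\begin{corollary}\label{cor exhaustion}
Suppose only that $\mu$ is proper modulo $G$, and that (A3) holds. Then the open sets $\{\ell\circ\mu<c\}$, for $c<\infty$, have well-defined quantizations. The multiplicity of a regular $\pi$ in them equals $Q(M_{\xi_\pi})$ for all $c>\ell(\xi_\pi)$. So \eqref{eq goal} holds for their limit as $c\to\infty$.
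\end{corollary}
\begin{proof}
On $\Crit(\mu)$ we have $\ell(\mu)=|\mu^\circ|$, which takes finitely many values below $c$ by Lemma \ref{lem finite}. So $\{\ell\circ\mu<c\}$, with any complete invariant metric, satisfies (A1)--(A3).
\end{proof}

For compact $G$, this is the multiplicity formula of \cite{HS1} for abelian stabilizers. If $M/G$ is compact, one may take $\theta=0$, and Theorem \ref{thm main} decomposes the graded $L^2$-kernel of $D$ itself. For $\R^n$ acting on $T^*\R^n$ all reduced spaces are points, and we obtain $Q(T^*\R^n)=L^2(\R^n)$.

\begin{example}
Let $G=\SL(2,\R)$, and let $\cO_k$ be the orbit of the discrete series representation with Harish-Chandra parameter $k\in\mathbb Z\setminus\{0\}$. Let $M=\cO_a\times\cO_{-b}$, with $a\geq b\geq1$. Then $M/G=[0,\infty)$, parametrized by hyperbolic distance $r$. If $q$ is the invariant quadratic form that equals $k^2$ on $\cO_k$, then $q(\mu)=a^2+b^2-2ab\cosh r$. So $\mu$ is proper modulo $G$, though not proper, and (A2) and (A3) hold. The nonempty regular reduced spaces are points with isotropy $\{\pm1\}$. We find that $Q(M)$ contains, once each, the principal series with central character $(-1)^{a+b}$ and the discrete series with positive parameters $a-b-1,a-b-3,\dots$. This agrees with Repka's decomposition of the corresponding tensor product \cite{Re}.
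\end{example}

The trivial representation is an integer combination of standard representations induced from discrete series. Changing their continuous parameters does not change their restrictions to $K$. So the trivial representation of $K$ is a finite sum $\sum_jc_j\pi_j|_K$, with $c_j\in\mathbb Z$ and $\pi_j$ regular tempered.

\begin{corollary}\label{cor invariant}
Assume (A1)--(A3) with $c=\infty$, and use the family of inner products of Proposition \ref{prop adapted}. The invariant index of \cite{HM1,HM2,Br2} of the deformed operator then equals $\sum_jc_jQ(M_{\xi_{\pi_j}})$.
\end{corollary}
\begin{proof}
This index is $m_\pi$ for trivial $\pi$ and $\theta=\theta_\mu$. Apply Theorems \ref{thm K types} and \ref{thm main}.
\end{proof}

For $\SL(2,\R)$, the invariant index is therefore $Q(M_\zeta)-Q(M_{\xi_+})-Q(M_{\xi_-})$. Here $\zeta$ is the parameter of any regular spherical principal series representation, and $\xi_\pm\in\cO_{\pm1}$.

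\section{An index at a representation}\label{sec index}

In this section $S$ may be any graded equivariant Clifford module.

\subsection{Properties of the operators $D_{\theta,\pi}$}

The initial domain of $D_{\theta,\pi}$ consists of the smooth invariant sections with cocompact support. Their values are smooth vectors. The operators $J_X=i\,d\pi^*(X)$ form a $\kg^*$-valued symmetric operator $J$ on $V_\pi^*$. Let $\mu^S_X$ be the endomorphism $-i(L_X-\nabla_{X^M})$ of $S$. Invariance of a section $s$ gives
\begin{equation}\label{eq invariance}
J_Xs=\bigl(-i\nabla^\theta_{X^M}+\langle\nu_\theta,X\rangle+\mu^S_X\bigr)s .
\end{equation}
Since $G$ is unimodular, we can integrate by parts over $M/G$. So $D_{\theta,\pi}$ is symmetric, and the Bochner formula gives
\begin{equation}\label{eq Bochner}
\|D_{\theta,\pi}s\|^2\geq\int_{M/G}\Bigl(|\nabla^\theta s|^2-C(1+|d\theta|)|s|^2\Bigr),
\end{equation}
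for a continuous invariant function $C$ that is independent of $\theta$ and $\pi$.

\begin{lemma}\label{lem basic}
The operator $D_{\theta,\pi}$ is essentially self-adjoint. For $\chi\in C_c^\infty(M/G)$, the operator $\chi(D_{\theta,\pi}+i)^{-1}$ is compact. There is an equivariant unitary isomorphism $L^2(S)\cong\int^\oplus\HH_\pi\otimes V_\pi\,d\pi$ that takes $D_\theta$ to $\int^\oplus D_{\theta,\pi}\otimes1\,d\pi$.
\end{lemma}
\begin{proof}
The group $e^{itD_\theta}$ is equivariant and has finite propagation speed. So it acts on smooth sections of $S\otimes V_\pi^*$, and preserves the initial domain. The first claim follows from \cite[Lemma 2.1]{Ch}.

By \eqref{eq Bochner}, the graph norm of $s$ bounds the first Sobolev norm of $\chi s|_N$. By \eqref{eq invariance} it also bounds $\|J_\kk\chi s\|$. So the component of $\chi s$ in high $K$-types of $V_\pi^*$ is uniformly small. The remaining $K$-types span a finite-dimensional space, and Rellich's lemma applies.

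For compactly supported smooth $s$, put $\hat s(\pi)=\int_G(g\cdot s)\otimes\pi^*(g)\,dg$, viewing Hilbert--Schmidt operators on $V_\pi^*$ as elements of $V_\pi^*\otimes V_\pi$. Since $M=G\times_KN$, the Plancherel theorem shows that $s\mapsto\hat s$ extends to the stated isomorphism. It intertwines the operators on a core for $D_\theta$, and hence intertwines their resolvents.
\end{proof}

We call an operator $D$ \emph{$\Lambda$-coercive} on a set if $\|Ds\|\geq\Lambda\|s\|$ for all $s$ supported in that set. The next lemma is a version of the results of \cite{An,GL}.

\begin{lemma}\label{lem excision}
\begin{enumerate}
\item If $D_{\theta,\pi}$ is $\Lambda$-coercive outside a cocompact set, for some $\Lambda>0$, then it is Fredholm.
\item Let two such operators $D_1$, $D_2$, on possibly different manifolds, agree on a common invariant open set $U$. Let $A\subset U$ be cocompact. There is a $\Lambda$, depending only on $A$ and the Riemannian manifold $U$, such that $\ind D_1=\ind D_2$ if both operators are $\Lambda$-coercive outside $A$.
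\end{enumerate}
\end{lemma}
\begin{proof}
For smooth invariant functions with $\chi^2+\chi'^2=1$, we have
\begin{equation}\label{eq IMS}
\|Ds\|^2=\|D\chi s\|^2+\|D\chi's\|^2-\|\gamma(d\chi)s\|^2-\|\gamma(d\chi')s\|^2 .
\end{equation}
Let $\chi$ have cocompact support, and equal $1$ near the given cocompact set. Then \eqref{eq IMS} bounds $\|s\|$ by a multiple of $\|Ds\|$ plus a compact term. This proves the first part.

For the second part, let $\chi$ be supported in $U$. Reverse the grading for $D_2$, and consider the odd operator
\[
\begin{pmatrix}D_1&\Lambda\chi\\ \Lambda\chi&-D_2\end{pmatrix}.
\]
Its off-diagonal part is relatively compact, so its index is $\ind D_1-\ind D_2$. Its square is $(D_1^2\oplus D_2^2)+\Lambda^2\chi^2+O(\Lambda)$. By \eqref{eq IMS} this is at least $\Lambda^2-O(\Lambda)$, which is positive for large $\Lambda$.
\end{proof}

The lemma remains true if bounded invariant endomorphisms are added to the operators. In the first part, one may add any bounded self-adjoint operator that commutes with invariant functions. One may also restrict to a reducing subspace that is stable under these functions.

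\subsection{The Fredholm property}\label{sec Fredholm}

\begin{lemma}\label{lem coercive}
For each $B>0$ there is a positive, continuous, invariant function $e_B$ on $M\setminus\nu_\theta^{-1}(\cN)$ with the following property. For all $\pi\in\widehat G_B$ and all positive invariant functions $f=1/u$, the operator $D_{f\theta,\pi}$ is $B$-coercive on the set where $u+|du|\leq e_B$. For trivial $\pi$, one may replace $\cN$ by $\{0\}$.
\end{lemma}
\begin{proof}
Let $x$ range over a compact subset of $N\setminus\nu_\theta^{-1}(\cN)$. If $u(x)$ is small, then Lemma \ref{lem Garding}, with $h=u(x)$, gives
\[
|(uJ-\nu_\theta)s|\geq\tfrac12\dist(\nu_\theta,\cN)\,|s|
\]
at $x$. For trivial $\pi$, the left hand side equals $|\nu_\theta|\,|s|$. By \eqref{eq invariance}, it follows that $|\nabla^{f\theta}s|\geq au^{-1}|s|$ for a constant $a>0$, if $u(x)$ is small. Also $|d(f\theta)|\leq u^{-2}(u|d\theta|+|du|\,|\theta|)$. So the integrand in \eqref{eq Bochner} is at least $u^{-2}\bigl(a^2-C'(u+|du|)\bigr)|s|^2$. This is at least $B^2|s|^2$ if $u+|du|$ is small.
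\end{proof}

For a taming form, we call $f=1/u$ \emph{admissible} if for every $B\in\mathbb N$ we have $u+|du|\leq e_B/2$ outside a cocompact set. By \cite[Lemma C.3]{HM1}, there are positive invariant functions $u$ with $u$ and $|du|$ below any given positive continuous invariant function. So admissible functions exist, and they can be chosen to satisfy the growth conditions of \cite{Br1,Br2} as well.

\subsection{The localized index}

Let $\theta$ be taming; here $M$ need not be complete. Choose a cocompact domain $M'$ with smooth boundary, containing $\nu_\theta^{-1}(\cN)$ in its interior. Attach the cylinder $\partial M'\times[0,\infty)$. Extend $S$ and $\theta$ by pulling them back along an equivariant map that pushes the cylinder into a thin collar. Do this, and extend the metric and connection, so that all data are translation invariant near infinity. We call the result a \emph{cylindrical model}.

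On such a model, $e_B$ can be taken bounded below outside any neighbourhood of $\nu_\theta^{-1}(\cN)$. So for large constants $T$, the operator $D_{T\theta,\pi}$ is as coercive there as we like. We define
\[
\ind_\pi(M,\theta)=\ind D_{T\theta,\pi}\qquad(T\text{ large}).
\]
It has the following properties.
\begin{itemize}
\item[(I1)] It depends only on a neighbourhood of $\nu_\theta^{-1}(\cN)$, and is additive over decompositions of this set into disjoint, closed, invariant pieces.
\item[(I2)] It is unchanged by deformations of the metric, the connection and $\theta$, as long as $\nu_\theta^{-1}(\cN)$ stays in a fixed cocompact set. It is also unchanged if a bounded, odd, symmetric, invariant endomorphism is added to $D$.
\end{itemize}
Property (I1) follows from Lemma \ref{lem excision}. Property (I2), and independence of $T$, hold because the operators involved form norm-continuous Fredholm families on one first Sobolev space. For trivial $\pi$ we write $\ind_G(M,\theta)$. Then all of the above holds with $\{0\}$ in place of $\cN$.

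\begin{proof}[Proof of Theorem \ref{thm finite}]
By Lemmas \ref{lem basic}--\ref{lem coercive}, it only remains to show that
\begin{equation}\label{eq m local}
m_\pi=\ind_\pi(M,\theta).
\end{equation}
Let $A$ be a cocompact neighbourhood of $\nu_\theta^{-1}(\cN)$ in the interior $U$ of $M'$. Let $\Lambda$ be as in Lemma \ref{lem excision}, and take $B\geq\Lambda$ with $\pi\in\widehat G_B$. Changing $u=1/f$ on a cocompact set is a relatively compact perturbation, so assume that $u=1$ on $M'$. Let $A'\supset M'$ be a cocompact set outside which $u+|du|\leq e_B/2$.

By completeness, there is an invariant function $w$ with $1/T\leq w\leq1$ and $|dw|\leq1$, equal to $1/T$ near $A'$ and to $1$ outside a cocompact set. For large $T$, we have $wu+|d(wu)|\leq e_B$ outside $A$. So $D_{\theta/(wu),\pi}$ is $\Lambda$-coercive outside $A$. It has index $m_\pi$, and it agrees with the model operator on $U$. Now apply Lemma \ref{lem excision}.
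\end{proof}

\section{Truncating the deformed Dirac operator}\label{sec truncate}

\subsection{A polytope}

Let $\kt\subset\kk$ be a maximal abelian subalgebra. We view weights as elements of $\kt^*$.

\begin{lemma}\label{lem polytope}
There are a compact convex polytope $\Delta\subset\kt^*$, containing the ball of radius $5$ about $0$, and a constant $c_0>0$, with the following property for large $R$. If $\alpha$ is a weight of $\kp_\C$, and exactly one of $\tau$ and $\tau+\alpha$ lies in $R\Delta$, then $|(\tau,\alpha)|\geq c_0R$.
\end{lemma}
\begin{proof}
Let $\alpha\neq0$ be a weight of $\kt$ in $\kg_\C$, with weight vector $e$ in $\kk_\C$ or $\kp_\C$. Then $[e,\bar e^{\,T}]$ is an element of $\kk_\C$ of weight zero, and is a nonzero multiple of the vector dual to $\alpha$. The Weyl element of the resulting copy of $\mathfrak{sl}_2$ acts on $\kt$ as the reflection in $\alpha$. So these reflections permute the weights, and generate a finite reflection group $W'$.

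Choose a regular vector $\rho'$ in the span of the weights. Let $\Delta$ be a large multiple of the product of the convex hull of $W'\rho'$ and a cube in the orthogonal complement of this span. The facets coming from the cube are parallel to all weights. Up to the action of $W'$, any other facet has a normal $\omega$ on an edge of the chamber of $\rho'$, and comes from the convex hull of $W'_\omega\rho'$. If $(\alpha,\omega)>0$, then all $W'_\omega$-translates of $\alpha$ are positive on this chamber, so $\alpha$ is positive on the facet.

Hence there is a $c_0>0$ such that $|(\cdot,\alpha)|\geq2c_0$ on every facet that is not parallel to $\alpha$. The segment from $\tau$ to $\tau+\alpha$ meets such a facet of $R\Delta$, so $|(\tau,\alpha)|\geq2c_0R-|\alpha|^2$.
\end{proof}

Let $b_0$ be the largest norm of a point of $\Delta$, and put $b=b_0+2$. In the rest of this section, $\delta>0$ is a small constant that depends only on $G$.

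\subsection{Two operators}

Let $\theta$ be taming. Apply Lemma \ref{lem normal} on a collar of $\partial M'$, and cut off the resulting form so that it vanishes on the rest of $M'$. By (I2), this does not change the indices. Pass to a cylindrical model, and write $N$ for its slice. Then $\theta=(\theta_N,\varphi)$ and $\nu=\nu_\theta|_N$ satisfy
\[
|\varphi|\leq2\ \text{ on }N,\qquad\dist(\nu,\cS_b)<\delta\ \text{ outside a compact set }N_0 .
\]
Rescale the metric on $N$ so that $\sum_i|k_i^N|^2\leq\delta^2$, and let $TN\oplus\kp$ be an orthogonal sum. Give $W=S|_N$ an invariant Clifford connection for which the $\gamma(p_j)$ are parallel. Let $D_N$ be its Dirac operator along $N$.

We will couple $D_N$ to a $K$-Hilbert space $F$, equipped with an odd operator $D_F$ and a $\kg^*$-valued operator $\hJ$. These depend on a small parameter $h>0$. There are two cases.
\begin{itemize}
\item[(a)] $F=V_\pi^*$ with $\pi\in\widehat G_B$, $D_F=0$ and $\hJ=hJ$.
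\item[(b)] $F=L^2(\overline{S_Y})$, $D_F=hD_Y+\gamma(\theta_Y)$, and $\hJ$ is multiplication by $\psi$.
\end{itemize}
In case (b), $Y$ is a $K$-manifold that is compact or has a cylindrical end, with $\sum_i|k_i^Y|^2\leq\delta^2$. It carries a graded Clifford module $S_Y$, an invariant one-form $\theta_Y$ and an equivariant map $\psi\colon Y\to\kg^*$, all translation invariant near infinity. We require that
\begin{equation}\label{eq Y}
\psi_\kk=\nu_{\theta_Y},\qquad\dist(\psi,\cN)<\delta,\qquad|\psi_\kk|,|\psi_\kp|\geq b+4\ \text{ outside a compact set }Y_0 .
\end{equation}

On $\HH=(L^2(W)\otimes F)^K$, with the graded tensor product, consider the operators
\[
\bD_t=hD_N-\gamma(\theta_N)+D_F+\sum_j\gamma(p_j)\bigl(t\hJ_{p_j}-\varphi_j\bigr),\qquad t\in[0,1],
\]
where $\varphi_j=\langle\varphi,p_j\rangle$. In case (a), \eqref{eq invariance} shows that $h^{-1}\bD_1$ equals $D_{\theta/h,\pi}$ up to a fixed bounded endomorphism. So for small $h$,
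\begin{equation}\label{eq case a}
\ind\bD_1=m_\pi .
\end{equation}

Let $L'_X$ be the difference between $L_X$ and the spin lift of $\operatorname{ad}(X)|_\kp$, acting on sections of $W$. These operators generate an action on $W$ of a connected finite cover of $K$. This action commutes with $K$, $D_N$, $\gamma(\theta_N)$ and the $\gamma(p_j)$, and preserves the connection. Let $P_\tau$ be its isotypic projection for the highest weight $\tau$, and put
\[
\Pi=\sum_{\tau\in h^{-1}\Delta}P_\tau,\qquad\Pi^\perp=1-\Pi,\qquad E=\Pi\gamma(\varphi)\Pi^\perp+\Pi^\perp\gamma(\varphi)\Pi .
\]
These operators act on $\HH$, and commute with invariant functions. We have $\|E\|\leq2$, and $\bD_t+E$ commutes with $\Pi$.

\subsection{Estimates}

Below, $s$ is a unit vector. The symbols $O(h)$ and $o(1)$ refer to $h\to0$ with the geometric data fixed. They are uniform in $s$, $t$ and $\pi\in\widehat G_B$. Let $\hn=h\nabla-i\theta_N$ in case (a), and $\hn=h\nabla-i\theta_N+i\theta_Y$ on $N\times Y$ in case (b). Let $\hL$ be the $\kk^*$-valued operator $-ihL'$. Since the vector fields $k_i^N$ and $k_i^Y$ are short, we have
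\begin{equation}\label{eq short}
\|(\hL-\nu_\kk)s\|\leq\delta\|\hn s\|+O(h),\qquad
\|(\hL-\hJ_\kk)s\|\leq\delta\|\hn s\|+O(h).
\end{equation}
The second inequality uses $K$-invariance of $s$, and the first does not. The operator $\Omega=\sum_i\hL_{k_i}^2$ equals $h^2(|\tau+\rho_K|^2-|\rho_K|^2)$ on the image of $P_\tau$. Hence
\begin{equation}\label{eq size}
\|\hL s\|\leq b_0+O(h)\ \text{ if }s=\Pi s,\qquad\|\hL s\|\geq5\ \text{ if }s=\Pi^\perp s .
\end{equation}

Put $\cE_t(s)^2=\|\hn s\|^2+\|(t\hJ_\kp-\varphi)s\|^2$. In the expansion of $\bD_t^2$, the curvature terms and the terms containing $d\theta_N$, $d\theta_Y$, $d\varphi$ and $d\psi$ are $O(h)$. In case (a) there are also commutators $[\hJ_{p_i},\hJ_{p_j}]=ih\hJ_{[p_i,p_j]}$. These are controlled by \eqref{eq short}, since $[\kp,\kp]\subset\kk$. We obtain
\begin{equation}\label{eq energy}
\|\bD_ts\|^2\geq(1-O(h))\,\cE_t(s)^2-O(h).
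\end{equation}

\begin{lemma}\label{lem end}
There is a constant $c_1>0$, depending only on $G$, such that the following holds for small $\delta$ and $h$. If $s$ is supported over $N\setminus N_0$, and either $t=1$ or $s=\Pi s$, then
\[
\|\bD_ts\|\geq c_1(1+\|\hn s\|).
\]
\end{lemma}
\begin{proof}
Let $\eta$ be within $\delta$ of $\cN$, and $\nu$ within $\delta$ of $\cS_b$. We claim that for small $\delta$ there are constants $a,\Lambda>0$, depending only on $G$, such that
\begin{align}
|\eta-\nu|^2&\geq a,\label{eq geom 1}\\
\Lambda\bigl(|\eta_\kk-\nu_\kk|^2+|t\eta_\kp-\nu_\kp|^2\bigr)+|\eta_\kk|^2&\geq(b_0+1)^2\quad\text{for all }t\in[0,1].\label{eq geom 2}
\end{align}
The first inequality holds because $\cS_b\cap\cN=\emptyset$. For the second, we may assume that $|\eta_\kk|\leq b_0+1$, and then $\eta$ is bounded. By compactness, it suffices to show that the bracket is nonzero for $\eta\in\cN$ and $\nu\in\cS_b$. Suppose it is zero. If $t>0$, then $\eta$ is normal, so $\eta=0$ and $\nu=0$. If $t=0$, then $\nu_\kp=0$, so $|\eta_\kk|=b>b_0+1$. Both are impossible.

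By \eqref{eq energy}, it is enough to bound $\cE_t(s)$ below by a positive constant. Suppose that $\cE_t(s)\leq\varepsilon$. Then $\|(\hJ_\kk-\nu_\kk)s\|\leq\varepsilon+o(1)$, by \eqref{eq short}. If $s=\Pi s$, then also $\|\hJ_\kk s\|\leq b_0+\varepsilon+o(1)$. Up to $o(1)$, the inequalities \eqref{eq geom 1} and \eqref{eq geom 2} hold pointwise as inequalities of quadratic forms, with $\hJ$ in place of $\eta$. This follows from Lemma \ref{lem Garding} in case (a), and from \eqref{eq Y} in case (b). So if $t=1$ or $s=\Pi s$, respectively, we get
\[
2\varepsilon^2\geq a-o(1)\qquad\text{or}\qquad2\Lambda\varepsilon^2+(b_0+\varepsilon)^2\geq(b_0+1)^2-o(1).
\]
Both fail for small $\varepsilon$.
\end{proof}

The next lemma is where normality of $\nu$ and the shape of $\Delta$ are combined.

\begin{lemma}\label{lem off diagonal}
There is a constant $C$, depending only on $G$, such that for all $s$ supported over $N\setminus N_0$,
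\[
\|Es\|\leq C\delta(1+\|\hn s\|)+O(h).
\]
\end{lemma}
\begin{proof}
Since $\varphi$ is equivariant, multiplication by $\varphi_j$ maps the image of $P_\tau$ into the sum of the images of the $P_{\tau+\alpha}$, where $\alpha$ runs over the weights of $\kp_\C$. So $E$ is the sum of the operators $\gamma(p_j)P_{\tau+\alpha}\varphi_jP_\tau$ for which exactly one of $\tau$ and $\tau+\alpha$ lies in $h^{-1}\Delta$. For these, the two eigenvalues of $\Omega$ differ by at least $c_0h$, by Lemma \ref{lem polytope}. With $s_\tau=P_\tau s$, this gives
\[
\|P_{\tau+\alpha}\varphi_js_\tau\|\leq(c_0h)^{-1}\|[\Omega,\varphi_j]s_\tau\| .
\]
Equivariance also gives $k_i^N(\varphi)=-[k_i,\varphi]$. Therefore
\[
[\Omega,\varphi]=2ih\sum_i[k_i,\varphi]\hL_{k_i}+O(h^2)
=2ih[\nu_\kk,\varphi]+2ih\sum_i[k_i,\varphi](\hL-\nu_\kk)_{k_i}+O(h^2).
\]
Outside $N_0$ we have $|[\nu_\kk,\varphi]|\leq C\delta$. So by \eqref{eq short},
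\[
\|P_{\tau+\alpha}\varphi_js_\tau\|\leq C\delta\bigl(\|s_\tau\|+\|\hn s_\tau\|\bigr)+O(h)\|s_\tau\| .
\]
For fixed $j$ and $\alpha$, the vectors on the left are mutually orthogonal. So are the $s_\tau$, and so are the $\hn s_\tau$. Sum the squares over $\tau$.
\end{proof}

\subsection{Computing the index}

Consider the $K$-equivariant operator
\[
A_h=\Pi\bigl(hD_N-\gamma(\theta_N)-\gamma(\varphi)\bigr)\Pi
\]
on $\Pi L^2(W)$. It does not involve $F$. Put $[F]=V_\pi^*$ in case (a). In case (b), let $[F]$ be the dual of $\sum_{\sigma\in\widehat K}\ind_\sigma(Y,\theta_Y)\,\sigma$, where the indices are those of $S_Y$.

\begin{proposition}\label{prop truncation}
For small $\delta$ and $h$, the operators $A_h$ and $\bD_1$ are Fredholm. If $I_h$ is the $K$-equivariant index of $A_h$, then in both cases
\[
\ind\bD_1=\dim\bigl(I_h\otimes[F]\bigr)^K .
\]
\end{proposition}
\begin{proof}
Choose $\delta$ so small that $\|Es\|\leq\frac12\|\bD_ts\|$ in the situations of Lemma \ref{lem end}. This is possible by Lemma \ref{lem off diagonal}. To prove that one of the operators below is Fredholm, it suffices to prove coercivity over $N\setminus N_0$ and over $Y\setminus Y_0$ separately, with constants independent of $h$. Indeed, the error terms in \eqref{eq IMS} are now $O(h^2)$.

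\emph{Step 1: decoupling.} For $u\in[0,1]$, the operator $\bD_1+uE$ is coercive over $N\setminus N_0$, by the choice of $\delta$. Over $Y\setminus Y_0$ we have $\cE_1(s)\geq b+2$, so $\|\bD_1s\|\geq3\geq\|E\|+1$. Hence $\ind\bD_1=\ind(\bD_1+E)$. This is the sum of the indices on $\Pi\HH$ and on $\Pi^\perp\HH$.

\emph{Step 2: high $K$-types.} We have $\|\hJ_\kk s\|\leq\|\hJ_\kp s\|+2\delta+O(h)$. In case (a) this holds because the Casimir operator $\sum J_{p_j}^2-\sum J_{k_i}^2$ is a bounded scalar. In case (b) it follows from \eqref{eq Y}. If $s=\Pi^\perp s$, then \eqref{eq short} and \eqref{eq size} give $\|\hn s\|^2+\|\hJ_\kp s\|^2\geq16$. By \eqref{eq energy}, with $0$ in place of $\varphi$, the operator $\bD_1+\gamma(\varphi)$ is bounded below by $3$ on $\Pi^\perp\HH$. It preserves this space, and $\|\gamma(\varphi)\|\leq2$. So $\bD_1+E$ is invertible on $\Pi^\perp\HH$.

\emph{Step 3: low $K$-types.} The operator $\sum\gamma(p_j)\hJ_{p_j}$ is bounded on $\Pi\HH$. In case (a), this is because only finitely many $K$-types of $\pi$ occur. The operators $\bD_t+E$ on $\Pi\HH$ are coercive over $N\setminus N_0$, by the choice of $\delta$. Over $Y\setminus Y_0$, the estimates \eqref{eq Y}, \eqref{eq short} and \eqref{eq size} give $\delta\|\hn s\|\geq5$, so $\|\bD_ts\|\geq3$. So these operators form a continuous Fredholm family, and we may take $t=0$.

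\emph{Step 4: the product.} On $\Pi\HH$ we have $\bD_0+E=A_h\otimes1+1\otimes D_F$. The two terms anticommute, so the kernel is $(\ker A_h\otimes\ker D_F)^K$.

To see that $A_h$ is Fredholm, let $s=\Pi s$ be a section of $W$ supported outside $N_0$. If $\cE_0(s)\leq\varepsilon$, then $\|\varphi s\|\leq\varepsilon$ and $\|\nu_\kk s\|\leq b_0+\varepsilon+O(h)$. For small $\varepsilon$ and $\delta$, this contradicts $\dist(\nu,\cS_b)<\delta$. The estimate \eqref{eq energy} for $t=0$ and Lemma \ref{lem off diagonal} hold for sections of $W$ too. So $A_h$ is coercive outside $N_0$ if $\delta$ is small. This completes case (a).

In case (b), only the $K$-types of $F$ dual to those of $\Pi L^2(W)$ contribute. On them, $\|hLs\|\leq b_0+O(h)$. Let $s$ lie in these $K$-types and be supported outside $Y_0$. For $u\geq1$, it follows from \eqref{eq Y} that $\delta\|(h\nabla+iu\theta_Y)s\|\geq u$. Hence $\|(hD_Y+u\gamma(\theta_Y))s\|^2\geq u^2-O(h)u$. So on these $K$-types, $hD_Y+u\gamma(\theta_Y)$ is Fredholm for all $u\geq1$. For large $u$, it is a multiple of the complex conjugate of the operator that defines $\ind_\sigma(Y,\theta_Y)$. So its index is given by $[F]$.
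\end{proof}

Theorem \ref{thm K types} follows from \eqref{eq case a} and case (a) of Proposition \ref{prop truncation}.

\subsection{The shifting trick}

We return to the original manifold $M$ and taming form $\theta$, and write $\nu=\nu_\theta$. Let $\pi$ be regular tempered, with orbit $\cO=G\cdot\xi$. The diagonal action on $M\times\cO=G\times_K(N\times\cO)$ is proper. The bundle $S|_N\boxtimes\overline{S_\pi}$ is a spinor bundle for $T(N\times\cO)\oplus\kp$. It therefore defines a $G$-equivariant $\Spin^c$-structure on $M\times\cO$.

For $y\in\cO$, the projection of $y$ onto $\kk_y$ has norm at most $\ell(\xi)$, by the computation leading to \eqref{eq pythagoras}. By Lemma \ref{lem select}, applied to $K$, there is a $K$-invariant form $\theta_\cO$ on $\cO$ for which $\nu_{\theta_\cO}(y)-y_\kk$ is bounded. Then $(\nu_{\theta_\cO},y_\kk)>0$ outside a compact set. By \eqref{eq segment}, \eqref{eq m local} and Theorem \ref{thm HSY},
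\begin{equation}\label{eq orbit index}
\sum_{\sigma\in\widehat K}\ind_\sigma(\cO,\theta_\cO)\,\sigma=\pi|_K .
\end{equation}
Put $\psi_\cO(y)=\nu_{\theta_\cO}(y)+y_\kp$, so that $\psi_\cO(y)-y$ is bounded. Let $\Theta_r$ be the invariant form on $M\times\cO$ given by the pair $(r\theta_N-\theta_\cO,\,r\varphi-y_\kp)$. Its momentum map on $N\times\cO$ is $r\nu-\psi_\cO$.

Let $M'$ be as before, with interior $U$, and put $N'=N\cap M'$. For each $C\geq0$, the set
\begin{equation}\label{eq near zero}
\{(x,y)\in N'\times\cO;\ |r\nu(x)-\psi_\cO(y)|\leq C\}
\end{equation}
is compact. On it, $\nu(x)=y/r+O(1/r)$, so $\ell(\nu(x))\to0$ uniformly as $r\to\infty$. For large $r$, it is therefore disjoint from $\partial N'\times\cO$.

\begin{proposition}\label{prop shift}
For large $r$, we have $m_\pi=\ind_G(U\times\cO,\Theta_r)$.
\end{proposition}
\begin{proof}
By the preceding remark and (I2), the right hand side is independent of large $r$. It is also unchanged by homotopies of $\theta$ in which $\nu$ avoids $\cN$ on $\partial M'$. So we may assume that $\theta$ has the form used to define $\bD_t$.

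Let $Y_0=\{y\in\cO;\,|y|\leq r'\}$, for a regular value $r'\in[(2b+9)r,(2b+10)r]$ of $|y|$. Let $Y$ be its cylindrical model, with $S_Y=S_\pi$, $\theta_Y=\theta_\cO/r$ and $\psi=\psi_\cO/r$. The maps $\psi$ are bounded independently of $r$, and $\ell(\psi)\to0$ as $r\to\infty$. So \eqref{eq Y} holds for large $r$, and $[F]=V_\pi^*$ by \eqref{eq orbit index}. Fix such an $r$. For small $h$, Proposition \ref{prop truncation} shows that $\bD_1$ has the same index in cases (a) and (b). By \eqref{eq case a}, this index is $m_\pi$.

In case (b), up to a fixed bounded endomorphism, $h^{-1}\bD_1$ is the Dirac operator on invariant sections over $G\times_K(N\times Y)$, deformed by $\Theta_r/rh$. The zeroes of $\nu-\psi$ correspond to those of $r\nu-\psi_\cO$ in $N'\times\cO$, and $|\nu-\psi|$ is bounded below outside any neighbourhood of them. By Lemmas \ref{lem coercive} and \ref{lem excision}, the index of $\bD_1$ equals $\ind_G(U\times\cO,\Theta_r)$ for small $h$.
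\end{proof}

\section{Dirac operators on $M\times\cO$ and $M_\xi$}\label{sec localize}

Consider the abstract momentum maps
\[
\Phi(x,y)=\mu(x)-y,\qquad\Phi_t(x,y)=\mu(x)+t\nu(x)-y
\]
on $M\times\cO$. For any abstract momentum map $\Psi$ on $M\times\cO$, the zero set of $V_\Psi$ meets $N\times\cO$ in
\[
Z(\Psi)=\{z\in N\times\cO;\ \Psi(z)\in\kk_z\}.
\]
On this set $\Psi=\Psi^\circ$. By Lemma \ref{lem finite} and continuity, the orbit $K\cdot\Psi(z)$ is locally constant on $Z(\Psi)$. By (I1), every compact, relatively open, $K$-invariant subset $C\subset Z(\Psi)$ has a localized index $\ind_G(C,\theta_\Psi)$.

\begin{definition}\label{def reduced}
Assume (A1), with $\ell(\xi)<c$. Then $Q(M_\xi)=\ind_G(C,\theta_\Phi)$, where $C$ is the zero set of $\Phi$ in $N\times\cO$.
\end{definition}

\subsection{Localization estimates}

If $\beta\in\kk$ acts on a real vector space $V$ by a skew-symmetric map, let $n_V(\beta)$ be the sum of the positive eigenvalues of $-i\beta$ on $V_\C$. For $z=(x,y)\in N\times\cO$ and $\beta\in\kk_z$, let $\Sigma_x=T_xM/T_x(G\cdot x)$, and set
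\[
d(z,\beta)=2\langle\Phi(z),\beta\rangle+n_{\Sigma_x}(\beta)-n_{\kg_x}(\beta).
\]

\begin{lemma}\label{lem vanishing}
Let $\Psi$ and $C$ be as above. If $d(z,\Psi(z))>0$ for all $z\in C$, then $\ind_G(C,\theta_\Psi)=0$.
\end{lemma}
\begin{proof}
We may assume that $\Psi(C)=K\cdot\beta$. Let $V$ be the set of points of $N\times\cO$ near $C$ that $\Psi_\kk$ maps into a small ball about $\beta$ in $\kk_\beta$. Then $G\times_{K_\beta}V$ is a neighbourhood of $G\cdot C$. Along $V$, its tangent bundle is $TV\oplus\kq$, where $\kq$ is the orthogonal complement of $\kk_\beta$ in $\kg$. We use a metric for which this sum is orthogonal.

For $\varepsilon\in(0,1]$, let $\Psi^\varepsilon$ be the equivariant map that equals $(1-\varepsilon)\beta+\varepsilon\Psi$ on $V$. Let $z\in V$ lie in a slice at a point of $C\cap V$, and suppose that $\Psi^\varepsilon(z)\in\kk_z$. Then $\dist(\beta,\kk_z)\leq|\Psi(z)-\beta|$. The left hand side takes finitely many values, so it is zero if $V$ is small enough. Then $\Psi(z)\in\kk_z$, so $z\in C$. Hence the fields $V_{\Psi^\varepsilon}$ all have the same zeroes, and we may replace $\Psi$ by $\Psi^\varepsilon$.

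Let $v$ be the vector field on $V$ generated by $\Psi^\varepsilon_\kk$. Up to a bounded endomorphism, the operator that defines the index is
\[
D_T=D_V-T\gamma(v)-\varepsilon T\gamma(\Psi_\kp),
\]
on $K_\beta$-invariant sections over $V$. Here $D_V$ is defined by a Clifford connection for which $\kq$ is parallel. On invariant sections $\nabla_{X^V}=-i\mu^S_X$ for $X\in\kk_\beta$, and hence
\begin{equation}\label{eq square}
D_T^2=\nabla^*\nabla+T^2\bigl(|v|^2+\varepsilon^2|\Psi_\kp|^2\bigr)+T\bigl(2\mu^S_\beta-4\sigma_{TV}+O(\varepsilon)\bigr)+O(1),
\end{equation}
where $\sigma_{TV}=-\frac i4\sum_j\gamma(e_j)\gamma(\nabla_{e_j}\beta^V)$. We bound the right hand side below locally, on all sections. Away from $C$, the term of order $T^2$ dominates.

Let $z\in C\cap V$. There $\sigma_{TV}$ is $-i$ times the spin lift of the action of $\beta$ on $T_zV$, and has norm $\frac12n_{T_zV}(\beta)$. Define $\sigma_\kq$ in the same way. The weight of $\beta$ on the determinant line is $2\langle\Phi(z),\beta\rangle$, so $\mu^S_\beta=\langle\Phi(z),\beta\rangle+\sigma_{TV}+\sigma_\kq$. The coefficient of $T$ at $z$ is therefore at least
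\[
2\langle\Phi(z),\beta\rangle-n_{T_zV}(\beta)-n_\kq(\beta)-O(\varepsilon).
\]
In a local orthonormal frame, let $w=Rv$, for a constant orthogonal matrix $R$ such that $R\circ\nabla v(z)$ is positive semidefinite. Expanding $\|\nabla s+Tw\otimes s\|^2\geq0$ gives
\[
\nabla^*\nabla+T^2|v|^2\geq T\operatorname{div}w .
\]
Now $\operatorname{div}w(z)$ is the trace norm of $\nabla v(z)$, which is $2n_{T_zV}(\beta)+O(\varepsilon)$.

We have $T_zV\oplus\kq\cong T_xM\oplus T_y\cO$. Also $n_\kq(\beta)=n_{T_y\cO}(\beta)=n_\kg(\beta)$, because $\beta$ acts trivially on $\kk_\beta$ and on the abelian algebra $\kg_y$. Hence
\[
n_{T_zV}(\beta)-n_\kq(\beta)=n_{T_xM}(\beta)-n_\kg(\beta)=n_{\Sigma_x}(\beta)-n_{\kg_x}(\beta).
\]
So for small fixed $\varepsilon$, the right hand side of \eqref{eq square} is at least $\frac12Td(z,\beta)-O(1)$ on sections supported near $z$. A partition of unity shows that $D_T$ is invertible on the cylindrical model for large $T$.
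\end{proof}

The next lemma adapts an inequality from \cite{PV} to real reductive groups.

\begin{lemma}\label{lem positive}
Assume (A3). If $z\in Z(\Phi_t)$ and $\beta=\Phi_t(z)\neq0$, then $d(z,\beta)>0$.
\end{lemma}
\begin{proof}
Write $z=(x,y)$. Since $\nu(x)$ annihilates $\kg_x$, we have $\langle\Phi(z),\beta\rangle=|\beta|^2$. The element $\mu(x)+t\nu(x)=y+\beta$ lies in the Cartan subalgebra $\kg_y$, and its centralizer $\kl$ contains $\kg_x$.

Conjugate $y$ to $\xi$, and let $\alpha$ be a root of $(\kl_\C,\kh_\C)$. Then $\alpha(\xi)=-\alpha(\beta)$ is imaginary, so $\alpha(\zeta)=0$. By the assumption on $\zeta$, this means that $\alpha$ is a root of $M_P$. Hence $\langle i\beta,\alpha^\vee\rangle=-\langle i\lambda,\alpha^\vee\rangle$ is a nonzero integer. Choose the positive roots of $\kl$ that make $i\beta$ dominant, with half-sum $\rho_\kl$. Then $i\beta-\rho_\kl$ is dominant too, so $(i\beta,i\beta-\rho_\kl)\geq0$. In other words,
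\[
2|\beta|^2\geq2(i\beta,\rho_\kl)=n_\kl(\beta)\geq n_{\kg_x}(\beta).
\]
So $d(z,\beta)\geq0$. Suppose that equality holds. Then $\beta$ acts trivially on $\Sigma_x$. It is not central in $\kg_x$, because $n_{\kg_x}(\beta)=2|\beta|^2>0$. So the kernel of the action of the compact Lie algebra $\kg_x$ on $\Sigma_x$ is a noncentral ideal, and hence is nonabelian. It fixes every point of a slice at $x$, which contradicts (A3).
\end{proof}

\subsection{Proof that quantization commutes with reduction}

\begin{proof}[Proof of Theorem \ref{thm main}]
By (A1) and adaptedness, we can choose $M'$ so large that $\ell(\mu+t\nu)>\ell(\xi)$ outside its interior $U$, for all $t\geq0$. Let $C_t$ be the zero set of $\Phi_t$ in $N\times\cO$. For bounded $t$, these sets lie in a fixed compact subset of $U\times\cO$. Put $q(t)=\ind_G(C_t,\theta_{\Phi_t})$, so that $q(0)=Q(M_\xi)$.

On $N'\times\cO$, the difference between $\Phi_r$ and $r\nu-\psi_\cO$ is bounded by a constant $C$ that is independent of $r$. So these maps have positive inner product outside the set \eqref{eq near zero}. For large $r$, Proposition \ref{prop shift} and \eqref{eq segment} give
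\[
m_\pi=\ind_G(U\times\cO,\theta_{\Phi_r}).
\]
By Lemmas \ref{lem vanishing} and \ref{lem positive}, the right hand side equals $q(r)$.

It remains to show that $q$ is locally constant. Given $t_0$, choose a relatively compact, $K$-invariant neighbourhood $U_0$ of $C_{t_0}$ whose closure meets $Z(\Phi_{t_0})$ only in $C_{t_0}$. For $t$ near $t_0$, we have $C_t\subset U_0$ and $Z(\Phi_t)\cap\partial U_0=\emptyset$. By Lemmas \ref{lem vanishing} and \ref{lem positive}, $q(t)=\ind_G(G\cdot U_0,\theta_{\Phi_t})$. By (I2), this equals $q(t_0)$.
\end{proof}

\subsection{An operator on $M_\xi$}

We finish by showing that Definition \ref{def reduced} agrees with the description in Subsection \ref{sec tempered}.

\begin{proposition}\label{prop orbifold}
If $\xi$ is a regular value of $\mu$, then $Q(M_\xi)$ is the index of the Dirac operator on $S_\xi\to M_\xi$. If the points with finite stabilizers are dense, then for any $\xi$ it is the index on $S_{\xi'}\to M_{\xi'}$, for all regular values $\xi'\in\kh^*$ close enough to $\xi$.
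\end{proposition}
\begin{proof}
Put $\Phi'(x,g\cdot\xi)=\mu(x)-g\cdot\xi'$, with $\xi'=\xi$ in the first case. We claim that $Q(M_\xi)$ is the index of $\theta_{\Phi'}$ localized at the zero set of $\Phi'$. Only the second case needs proof.

Take $U_0$ as above, for $t_0=0$. If $U_0$ is small, then at its points $z=(x,y)$ the element $\mu(x)$ is regular semisimple, so $\kg_x$ is abelian. Also $\Phi^\circ(z)=0$ there, by Lemma \ref{lem finite}. For nonzero $\beta\in\kk_z$, this gives $d(z,\beta)=n_{\Sigma_x}(\beta)$, which is positive because generic stabilizers are finite. For $\xi'$ near $\xi$, the zeroes of $\Phi'$ lie in $G\cdot U_0$, and $Z(\Phi')$ misses $\partial U_0$. The claim follows from (I2) and Lemma \ref{lem vanishing}.

Let $\mathcal Z$ be the zero set of $\Phi'$ in $M\times\cO$. Since $\xi'$ is a regular value, $G$ acts locally freely on $\mathcal Z$. A neighbourhood of $\mathcal Z$ is equivariantly diffeomorphic to a neighbourhood of $\mathcal Z\times\{0\}$ in $\mathcal Z\times\kg^*$, with $\Phi'$ the projection. By \eqref{eq reduced}, invariant sections are sections of $S_{\xi'}\otimes\bigwedge\kg_\C$ over the Euclidean orbifold vector bundle $\mathcal Z\times_G\kg^*\to M_{\xi'}$.

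By (I2) and Lemma \ref{lem excision}, the index can be computed from the sum of two operators on this bundle. One is the horizontal lift of the Dirac operator of $M_{\xi'}$, for a metric connection. The other is the fibrewise operator \eqref{eq Bott}, with its second term multiplied by a large constant. The latter is invariant under the orthogonal group of the fibre, so the two anticommute. Its kernel is spanned by one even, invariant Gaussian. So the graded kernel of the sum is that of the Dirac operator on $M_{\xi'}$.
\end{proof}

\appendix

\section{An estimate for unitary representations}\label{app estimate}

For a real affine function $a(\eta)=\langle\eta,X\rangle+a_0$ on $\kg^*$, write $a(hJ)=hJ_X+a_0$.

\begin{lemma}\label{lem Garding}
Let $\mathcal A$ be a compact set of tuples $(a_1,\dots,a_l)$ of real affine functions on $\kg^*$. Suppose that $|\eta_\kk|^2\leq C\bigl(1+\sum_ja_j(\eta)^2\bigr)$ for all these tuples, with one constant $C$. Let $B,\varepsilon>0$. Then for all small enough $h>0$,
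\[
\sum_j\|a_j(hJ)v\|^2\geq\inf_{\eta\in\cN}\sum_ja_j(\eta)^2-\varepsilon
\]
for all tuples in $\mathcal A$, all $\pi\in\widehat G_B$ and all smooth unit vectors $v\in V_\pi^*$.
\end{lemma}
\begin{proof}
Suppose that the inequality fails along a sequence of $h\to0$, $\pi$, $v$ and tuples, where the tuples converge to $(a_1,\dots,a_l)$. The left hand sides are then bounded. The components of $\eta_\kk$ are linear combinations of $1$ and the functions in a tuple, with bounded coefficients. So $\|hJ_\kk v\|$ is bounded. Since the Casimir operator acts by bounded scalars, $\|hJv\|$ is bounded.

Consider the functions $F_h(X)=(\pi^*(\exp hX)v,v)$ on $\kg$. For bounded $X$ and $X'$, we have
\[
\exp(-hX')\exp(hX)=\exp h\bigl(X-X'+O(h|X-X'|)\bigr).
\]
So the $F_h$ are uniformly Lipschitz on bounded sets, and a subsequence converges to a function $F$ that is positive definite on the additive group $\kg$. By Bochner's theorem, $F(X)=\int e^{-i\langle\eta,X\rangle}dm(\eta)$ for a probability measure $m$ on $\kg^*$.

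Let $p$ be a homogeneous invariant polynomial of degree $k>0$ on $\kg^*$. Its symmetrization is a bi-invariant differential operator on $G$, which acts on the matrix coefficients by bounded scalars. In the coordinates $X\mapsto\exp hX$, this operator multiplied by $h^k$ converges to $p(\partial)$, with smooth convergence of the coefficients on bounded sets. So $p(\partial)F=0$ as a distribution, and $p$ vanishes on the support of $m$. Taking $p(\eta)=\tr\eta^k$ for all $k$, we see that $m$ is supported in $\cN$.

The spectral measure of $hJ_X$ in the vector $v$ has Fourier transform $t\mapsto F_h(tX)$. So it converges weakly to the image of $m$ under $\langle\cdot,X\rangle$. By Fatou's lemma and boundedness of $\|hJv\|$, the lower limit of the left hand sides is at least $\int\sum_ja_j^2\,dm\geq\inf_\cN\sum_ja_j^2$. Since this infimum is upper semicontinuous in the tuple, we have a contradiction.
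\end{proof}

\end{document}
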